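\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\g}{\mathfrak g}
\newcommand{\I}{\mathcal I}
\newcommand{\E}{\mathcal E}
\newcommand{\Orb}{\mathcal O}
\newcommand{\cC}{\mathcal C}

\begin{document}

\title[Stable Intersections of Limit Sets]{Stable Intersections of Kleinian Limit Sets in Higher Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Lambda_1,\Lambda_2\subset S^d$, $d\ge2$, be limit sets of Zariski dense convex cocompact groups whose dimensions add up to more than $d$. We prove that the set of M\"obius maps $g$ for which $g\Lambda_1$ meets $\Lambda_2$ is the closure of its interior, and that the same holds for the sum $\Lambda_1+\Lambda_2\subset\R^d$. This answers the higher dimensional form of Palis' problem for these sets, with no hypothesis of genericity, thickness or arithmeticity. The proof turns the exponential equidistribution of \emph{holonomy}, due to Sarkar and Winter, into a non-concentration property for intersections, and then runs an induction on scales.
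\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $d\ge2$. The group $G=\SO(d+1,1)^\circ$ acts on $\mathbb H^{d+1}$ by isometries and on $S^d=\R^d\cup\{\infty\}$ by M\"obius maps. Let $\Gamma_1,\Gamma_2<G$ be Zariski dense convex cocompact subgroups, with limit sets $\Lambda_1,\Lambda_2$ of Hausdorff dimensions $\delta_1,\delta_2$. The main examples are Schottky groups, whose limit sets are conformal Cantor sets. Consider the closed set
\[
\I=\{g\in G: g\Lambda_1\cap\Lambda_2\ne\varnothing\}.
\]
An interior point of $\I$ is a \emph{stable intersection}: no small motion separates the two sets. If $\delta_1+\delta_2<d$, then $\I$ is a null set.

Whether the opposite inequality forces stable intersections, and interior points in arithmetic sums, is a problem which goes back to Palis \cite{Pal87} and the study of homoclinic bifurcations. On the line, Moreira--Yoccoz \cite{MY01} gave a positive answer for generic pairs of regular Cantor sets. Ara\'ujo--Moreira--Zamudio \cite{AMZ21} extended this to generic pairs of conformal Cantor sets in the plane; theirs is the closest earlier result. Both proofs rest on random smooth perturbations in a very large number of parameters. They do not apply to a prescribed pair, and such perturbations are not available among Kleinian groups, whose deformation spaces are finite dimensional.

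Our main theorem covers every pair, in every dimension $d\ge2$.

\begin{theorem}\label{thm:main}
If $\delta_1+\delta_2>d$, then $\I$ is the closure of its interior.
\end{theorem}

Translations form a null subset of $G$, but we can still deduce the following.

\begin{theorem}\label{thm:sum}
If $\delta_1+\delta_2>d$ and $\Lambda_1,\Lambda_2\subset\R^d$, then $\Lambda_1+\Lambda_2$ and $\Lambda_1-\Lambda_2$ are the closures of their interiors in $\R^d$.
\end{theorem}

For instance, if $\Lambda\subset\mathbb C$ is the limit set of any Schottky group with $\dim\Lambda>1$, then $\Lambda+\Lambda$ contains a disc.

For prescribed sets, stable intersections have been obtained from thickness conditions and explicit constructions \cite{New79,Buz97,Bie20,Yav23}. Hypotheses on dimension have led to weaker conclusions: positive measure for almost every relative position \cite{Mat84}, formulas for the dimension of sums and projections \cite{HS12}, and recently the absolute continuity of certain convolutions and projections \cite{ARW26,JS26}.

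\begin{remark}
Stability refers here to the relative position of the two sets, the groups being fixed. We do not treat the case $\delta_1+\delta_2=d$, or planar Cantor sets defined by maps which are not M\"obius.
\end{remark}

\subsection{Outline of the proof of Theorem \ref{thm:main}}
We regard $h\in G$ as a \emph{configuration} of the two sets. Zooming in replaces $h$ by $b^{-1}ha$ with $(a,b)\in\Gamma_1\times\Gamma_2$. If $g\notin\I$, then the orbit $\Gamma_2g\Gamma_1$ is locally finite. We show that if such an orbit is well spread at one small scale $\rho$, then it is well spread at scale $\rho^2$. Iteration gives a contradiction. Being well spread at one scale is an open condition, and the theorem follows.

The idea which we take from Sarkar--Winter \cite{SW21} is to treat length and holonomy as a single quantity. Zariski density moves this quantity in every direction, and a non-concentration property makes that motion visible on a fractal. We use the idea twice. First, their mixing theorem shows that holonomy is equidistributed along a typical intersection $\Lambda_1\cap h^{-1}\Lambda_2$. Hence the intersection, whose dimension may be tiny, cannot concentrate near any algebraic hypersurface. Second, we play this property against the adjoint action, now on all of $\g$. With a discretized projection theorem, this shows that zooming in raises the dimension of a set of configurations until it is almost full.

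There are three difficulties. The relevant subspaces of $\g^*$ are not in general position when $d\ge3$; we extract a family of lines from them by taking sums and intersections. Different zooms may lead to almost the same configuration; we replace the usual arithmetic closing lemma by an extremal argument. Finally, zooming in can lose the intersection altogether; equidistribution shows that this loss is negligible.

The passage from positive to almost full dimension, followed by a spectral argument, is the scheme of \cite{BFLM11,LM23}. Our one-step entropy inequality is a version of the multislicing method of B\'enard--He \cite{BH24}, and the use of submodularity is in the spirit of \cite{BH25}.

\subsection{Organization of the paper}
Section \ref{sec:prelim} collects background and $L^2$ estimates, and Section \ref{sec:count} contains the counting estimates. In Section \ref{sec:spread} we state the main technical theorem and derive Theorems \ref{thm:main} and \ref{thm:sum} from it. Its ingredients are developed in Sections \ref{sec:ncp}--\ref{sec:const}, and it is proved in Section \ref{sec:proof}.

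\section{Preliminaries}\label{sec:prelim}
Passing to subgroups of finite index, we assume that $\Gamma_1,\Gamma_2$ are torsion-free. Put
\[
\gamma=\delta_1+\delta_2-d>0,\qquad s=\tfrac12\min(\gamma,1),\qquad N=\dim G\ge3d.
\]
We write $X\lesssim Y$ for $X=O(Y)$. The constants $C,C'$ may change from line to line. We give $G$ a left invariant Riemannian metric and a Haar measure $dh$, and $S^d$ the chordal metric.

Let $o$ be the center of the ball model and $K$ its stabilizer. Let $n_w(x)=x+w$ and $D_T(x)=x/T$. Let $L=\R_{>0}\times\SO(d)$ be the group of linear similarities, of dimension $q=N-2d$. Every $g$ with $g0\ne\infty$ is uniquely a product $n_wl\bar n$, where $l\in L$ and $\bar n$ fixes $0$ with derivative the identity. Right multiplication by $D_{e^t}$ is the frame flow. A frame $y\in G$ has forward endpoint $y0$ and backward endpoint $y\infty$.

Put $\|g\|=e^{\dist(o,go)}$. Writing $g=kD_{\|g\|}k'$ with $k,k'\in K$, set $\xi^+(g)=k0$ and $\xi^-(g)=k'^{-1}\infty$. The action of $g$ on $S^d$ and right multiplication by $g$ on $G$ are $O(\|g\|)$-Lipschitz. If $|x-\xi^-(g)|\gtrsim1$, then $|g'(x)|\asymp\|g\|^{-1}$ and $|gx-\xi^+(g)|\lesssim\|g\|^{-1}$.

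\subsection{Patterson--Sullivan measures}
We use the following standard facts \cite{Sul79}. The Patterson--Sullivan measure $\mu_i$ is $\delta_i$-conformal under $\Gamma_i$, and $\mu_i(B(x,r))\asymp r^{\delta_i}$ for $x\in\Lambda_i$ and $r\le2$. If $a\in\Gamma_i$ and $\|a\|\asymp T$, then $\xi^\pm(a)$ lie within $O(1/T)$ of $\Lambda_i$. A ball of radius $1/T$ contains $\xi^+(a)$ for $O(1)$ such $a$. There is $r_0$ such that all rays from $o$ to $\Lambda_i$ stay within $r_0$ of $\Gamma_io$.

Fix $C_0=e^{2r_0+1}$, $\Omega_0=\{\|h\|<2C_0\}$ and $\Omega=\{\|h\|\le3C_0\}$. Unless stated otherwise, configurations and integrals $dh$ range over a fixed compact neighborhood of $\Omega$.

\subsection{Slices and edges}
The \emph{slice} of $h$ at scale $\rho$ is
\[
S_\rho(h)=\{x\in S^d:\dist(x,\Lambda_1)\le\rho,\ \dist(hx,\Lambda_2)\le\rho\}.
\]
Let $\psi_\rho(z,y)$ be the indicator of $|z-y|\le\rho$ divided by the volume of a ball of radius $\rho$. For a measure $\lambda$ on $S^d\times S^d$, put
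\[
F_\rho(h;\lambda)=\int\psi_\rho(hx,y)\,d\lambda(x,y).
\]
We write $F_\rho(h)$ if $\lambda=\mu_1\times\mu_2$, and $F_\rho(h;Y)$ if $\lambda=\mu_1|_Y\times\mu_2$. With $\lambda=\mu_1\times\mu_2$ and $r\ge\rho$, also put
\[
\E_{\rho,r}(h)=\iint_{|x-x'|\le r}\psi_\rho(hx,y)\psi_\rho(hx',y')\,d\lambda(x,y)\,d\lambda(x',y').
\]
We will use without comment that $F_\rho(h;\lambda)\lesssim F_{C\rho}(\tilde h;\lambda)$ when $\dist(h,\tilde h)\lesssim\rho$, where $C=2$ is allowed if $\dist(h,\tilde h)/\rho$ is small. The same applies to $\E$.

Let $Z$ be a $\rho$-separated subset of $S_{C\rho}(h)$. Each point of $Z$ gives a ball of $\mu_1\times\mu_2$-measure $\gtrsim\rho^{d+\gamma}$ near the graph of $h$, and these balls have bounded overlap. Therefore
\begin{equation}\label{eq:slice}
\#Z\lesssim\rho^{-\gamma}F_{C'\rho}(h),\qquad \#\{(z,z')\in Z^2:|z-z'|\le r\}\lesssim\rho^{-2\gamma}\E_{C'\rho,C'r}(h).
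\end{equation}

\begin{definition}[Edge]
A pair $(a,b)\in\Gamma_1\times\Gamma_2$ is a \emph{$T$-edge} at $h$ if $\|a\|\asymp T$ and $\|b^{-1}ha\|\lesssim1$. Its \emph{endpoint} is $b^{-1}ha$.
\end{definition}

Our statements about edges hold for each choice of these implied constants, with exponents which do not depend on the choice. For a $T$-edge at $h$, the points $hao$ and $bo$ are at bounded distance. Hence $\|b\|\asymp T$ and $\xi^+(a)\in S_{C/T}(h)$, and a ball of radius $1/T$ contains $\xi^+(a)$ for $O(1)$ edges. So there are $O(T^\gamma F_{C/T}(h))$ such edges. Note also that $(a^{-1},b^{-1})$ is a $T$-edge at the endpoint. The same reasoning applies to any fixed $g\in G$ and gives:
\begin{equation}\label{eq:finite}
\text{if $g\notin\I$, a bounded set contains $b^{-1}ga$ for only finitely many $(a,b)$.}
\end{equation}

Fix $\theta_0>0$ such that the two ends of a long geodesic passing within $r_0$ of $o$ are seen from $o$ at chordal distance at least $3\theta_0$. Fix a finite partition of $S^d$ into pieces of diameter at most $\theta_0$. Let $Y(a)$ be the union of the pieces which meet $\{x:|x-\xi^-(a)|\ge3\theta_0\}$.

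\begin{lemma}\label{lem:cover}
There exists $c_1>0$ such that the following holds for large $T$.
\begin{enumerate}
\item If $x\in\Lambda_1$, $y\in\Lambda_2$ and $|hx-y|\le c_1/T$, then there is $(a,b)$ with $T\le\|a\|\le C_0T$ and $\|b^{-1}ha\|\le C_0$, such that $|a^{-1}x-\xi^-(a)|\ge3\theta_0$ and $|b^{-1}y-\xi^-(b)|\ge3\theta_0$.
\item For all $\rho\le1$ and Borel sets $Y\subset S^d$,
\[
T^\gamma F_{c_1\rho/T}(h;Y)\lesssim\sum F_\rho(b^{-1}ha;Y(a)),
\]
the sum being over the $(a,b)$ with $T\le\|a\|\le C_0T$, $\|b^{-1}ha\|\le C_0$ and $\dist(\xi^+(a),Y)\le C/T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z\in[o,x)$ be at distance $\log T+r_0$ from $o$, and choose $a$ with $\dist(ao,z)\le r_0$. If $T$ is large and $c_1$ is small, then $hz$ is within distance $1$ of a point of $[o,y)$. Choose $b$ with $bo$ within $r_0$ of that point. This proves (1).

If $|hx-y|\le c_1\rho/T$, then $|b^{-1}hx-b^{-1}y|\le\rho$, after decreasing $c_1$. By conformality, the set of such $(x,y)$ assigned to $(a,b)$ has measure $\lesssim T^{-d-\gamma}\rho^dF_\rho(b^{-1}ha;Y(a))$. Summing gives (2).
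\end{proof}

\subsection{The intersection density}
The next lemma is a transversality estimate of a familiar kind; compare \cite{Mat84,PS00}.

\begin{lemma}\label{lem:L2}
For $\rho\le r$ we have $\int\E_{\rho,r}\,dh\lesssim r^\gamma$. If $\rho\le\tau\le1$ and $\lambda(B(p,r))\lesssim r^{d+s}$ for all $p$ and all $r\ge\rho$, then
\[
\int|F_\rho(h;\lambda)-F_\tau(h;\lambda)|^2\,dh\lesssim\tau^s.
\]
\end{lemma}

\begin{proof}
Let $\chi\in C_c^\infty(G)$ be a nonnegative cutoff, and let $|x-x'|=t$. The image of $\chi\,dh$ under $h\mapsto(hx,hx')=(z,z')$ is supported on $|z-z'|\asymp t$. Its density is $O(t^{-d})$, because the stabilizer of a point contains all similarities of the tangent space. The density is $O(t^{-d-1})$-Lipschitz in $z$. Indeed, any unit vector at $z$ is the value of a field in $\g$ of norm $O(1/t)$ which vanishes at $z'$, and we can differentiate $\chi$ along this field.

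Let $p=(x,y)$ and $p'=(x',y')$. Then
\[
\int\chi(h)\psi_{\rho_1}(hx,y)\psi_{\rho_2}(hx',y')\,dh\lesssim(|p-p'|+\rho_1+\rho_2)^{-d}.
\]
For if $|p-p'|\ge C(\rho_1+\rho_2)$, the integral vanishes unless $t\asymp|p-p'|$. Otherwise we bound the factor with the larger radius by its supremum. Summation over dyadic values of $|p-p'|\lesssim r$ gives the first claim.

The function $\psi_\rho-\psi_\tau$ has mean zero. If it is used in both factors, the integral is therefore $O(\min((|p-p'|+\rho)^{-d},\tau|p-p'|^{-d-1}))$. Integrating against $\lambda\times\lambda$ gives the second claim, as $0<s<1$.
\end{proof}

Thus $F_\rho$ converges in $L^2$ to a function $F$ as $\rho\to0$, and the functions $F_\rho^2$ are uniformly integrable.

\begin{corollary}\label{cor:compare}
Let $Y\subset S^d$ be Borel, $\rho\le\tau\le1/2$ and $\zeta>0$. Outside a set covered by $O(\tau^s\zeta^{-2}\rho^{-N})$ balls of radius $\rho$, we have $F_\rho(h;Y)+\zeta\asymp F_\tau(h;Y)+\zeta$.
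\end{corollary}

\begin{proof}
Outside a set $X$ of measure $O(\tau^s\zeta^{-2})$, the values of $F_r(\cdot\,;Y)$ for $r\in\{\rho/2,2\rho,\tau/2,2\tau\}$ differ by at most $\zeta$. The claim holds at every point within a small multiple of $\rho$ of the complement of $X$. So the points where it fails have a neighborhood of radius $\asymp\rho$ contained in $X$, which gives the covering bound.
\end{proof}

\section{Counting with holonomy}\label{sec:count}
Let $\Gamma$ be one of the two groups, with exponent $\delta$, measure $\mu$, and Bowen--Margulis--Sullivan probability measure $\mathsf m$ on $\Gamma\backslash G$. On compact sets, the lift $\tilde{\mathsf m}$ to $G$ is comparable to $d\mu(y0)\,d\mu(y\infty)\,dl$.

\begin{theorem}[{\cite[Theorem 1.1]{SW21}}]\label{thm:SW}
There exist $\eta>0$ and $r\in\mathbb N$ such that for all $\phi,\psi\in C_c^r(\Gamma\backslash G)$ and $T\ge1$,
\[
\int\phi(xD_T)\psi(x)\,d\mathsf m(x)=\mathsf m(\phi)\mathsf m(\psi)+O(T^{-\eta}\|\phi\|_{C^r}\|\psi\|_{C^1}).
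\]
\end{theorem}

Let $\sigma$ be small. Partition $S^d$ and $L$ into cells comparable to balls of radius $\sigma$. For each cell $I\subset S^d$, choose $k_I,k_I'\in K$ with $k_I0\in I$ and $k'_I\infty\in I$, and let $I^*$ be the $C\sigma$-neighborhood of $I$. If $\|a\|\asymp T\ge1/\sigma$, $\xi^+(a)\in I$ and $\xi^-(a)\in I'$, then
\begin{equation}\label{eq:bruhat}
a=k_I\,n_{w_a}D_T\,l_a\bar n_a\,k_{I'}'^{-1},
\end{equation}
where $|w_a|\lesssim\sigma$, $\dist(\bar n_a,e)\lesssim\sigma$, and $l_a$ lies in a fixed compact subset of $L$. The element $l_a$ records both length and holonomy. The \emph{type} of $a$ consists of $I$, $I'$ and the cell of $l_a$. There are $O(\sigma^{-N})$ types. Put $x_a=k_Iw_a$, which is within $O(1/T)$ of $\xi^+(a)$.

The next lemma is the usual passage from mixing to bisector counting, as in \cite{MO15}.

\begin{lemma}\label{lem:bisector}
There exists $A_0$ such that if $\tau\le\sigma$ and $T\ge\tau^{-A_0}$, then the number of $a\in\Gamma$ of a given type with $x_a$ in a given ball of radius $\tau$ is $O(T^\delta\tau^\delta\sigma^{\delta+q})$.
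\end{lemma}

\begin{proof}
Choose limit points $x_1,x_2$ at distance $\gtrsim1$ from $I'$ and $I$ respectively. Let $X_a$ be the set of frames $y=k_In_wl\bar n$ with $y0\in aB(x_1,\sigma)$, $y\infty\in B(x_2,\sigma)$ and $\dist(l,e)\le\sigma$. Then $\tilde{\mathsf m}(X_a)\gtrsim(\sigma/T)^\delta\sigma^{\delta+q}$.

All the sets $X_a$ lie in one box, of size $O(\tau)$ in the forward endpoint and $O(\sigma)$ in the other coordinates. Its measure is $O(\tau^\delta\sigma^{\delta+q})$. By \eqref{eq:bruhat},
\[
a^{-1}yD_T=k'_{I'}\bar n_a^{-1}l_a^{-1}n_{T(w-w_a)}\,l\,(D_T^{-1}\bar nD_T),
\]
and this frame has forward endpoint in $B(x_1,\sigma)$. So all the sets $a^{-1}X_aD_T$ lie in one ball of radius $O(\sigma)$, of measure $O(\sigma^{2\delta+q})$. Apply Theorem \ref{thm:SW} to the periodizations of smooth majorants of the box and the ball. We get
\[
\sum_a\tilde{\mathsf m}(X_a)\lesssim\tau^\delta\sigma^{3\delta+2q}+T^{-\eta}\tau^{-O(1)},
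\]
and the first term dominates when $A_0$ is large.
\end{proof}

Fix an integer $A_1\ge(7N+1)/s$ and then an integer $A\ge(A_0+2)A_1$. Given $\sigma$, we set
\begin{equation}\label{eq:scales}
\tau=\sigma^{A_1},\qquad T=\sigma^{-A}.
\end{equation}

\begin{proposition}\label{prop:regular}
Let $\sigma$ be small. Outside a set covered by $O(\sigma(\sigma/T)^{-N})$ balls of radius $\sigma/T$, every $h$ has the following properties.
\begin{enumerate}
\item For every type, with first cell $I$, and every ball $B\subset G$ of radius $\sigma$, the number of $T$-edges $(a,b)$ at $h$ with $a$ of that type and endpoint in $B$ is
\[
\lesssim T^\gamma\sigma^{N+q+\gamma}\bigl(F_{C\tau}(h;I^*)+\sigma^{d+1}\bigr).
\]
\item The number of $T$-edges at $h$ with endpoint in $B(h',\sigma)$ is
\[
\lesssim T^\gamma\sigma^N(F_{C\tau}(h)+\sigma)F_{C\sigma}(h').
\]
\item $F_{C\tau}(h)+\sigma\asymp F_{c_1\sigma/T}(h)+\sigma$.
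\end{enumerate}
\end{proposition}

\begin{proof}
Consider an edge as in (1). Let $I,I'$ and $I_2,I_2'$ be the cells attached to $a$ and $b$. Write
\[
n_{-w_b}k_{I_2}^{-1}hk_In_{w_a}=n_vl\bar n,\qquad v=k_{I_2}^{-1}hx_a-w_b.
\]
Here $|v|\lesssim1/T$, and $l$ is determined up to $O(\sigma)$ by $h$, $I$ and $I_2$. By \eqref{eq:bruhat}, the element $k_{I_2'}'^{-1}(b^{-1}ha)k'_{I'}$ is within $O(\sigma)$ of the affine map $l_b^{-1}n_{Tv}\,l\,l_a$, which fixes $\infty$. Hence $h$, $B$ and the type of $a$ leave $O(1)$ choices for $I_2$ and $I_2'$, and then determine $l_b$ and $Tv$ up to $O(\sigma)$.

Fix one of the $O(1)$ possible types of $b$. Let $\lambda$ give mass $T^{-d-\gamma}$ to $(x_a,x_b)$ for each pair $(a,b)$ of the two types. Then $|v-v_0|\lesssim\sigma/T$, where $v_0$ belongs to a fixed net of $O(\sigma^{-d})$ vectors of length $O(1/T)$. With $n=k_{I_2}n_{v_0}k_{I_2}^{-1}$, the number of edges in question is
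\[
\lesssim T^\gamma\sigma^dF_{C\sigma/T}(n^{-1}h;\lambda).
\]

We have $\lambda(B(p,r))\lesssim\max(r,1/T)^{d+\gamma}\lesssim r^{d+s}$ for $r\ge\sigma/T$. There are $O(\sigma^{-3N})$ pairs $(\lambda,n)$. By Lemma \ref{lem:L2}, outside a set of $h$ of measure $O(\sigma^{-7N}\tau^s)=O(\sigma)$, all of them satisfy
\[
F_{C\sigma/T}(n^{-1}h;\lambda)\le F_\tau(n^{-1}h;\lambda)+\sigma^{2N}.
\]
The measure $\lambda$ lives within $O(1/T)$ of $\Lambda_1\times\Lambda_2$. By Lemma \ref{lem:bisector}, it gives mass $O(\tau^{d+\gamma}\sigma^{d+\gamma+2q})$ to balls of radius $\tau$. Therefore $F_\tau(n^{-1}h;\lambda)\lesssim\sigma^{d+\gamma+2q}F_{C\tau}(h;I^*)$. Since $N=2d+q$, this gives (1) outside a set of measure $O(\sigma)$. Moving $h$ by $\sigma/T$ moves the endpoints by $O(\sigma)$, which only affects the constants. The covering bound follows as in Corollary \ref{cor:compare}.

For (2), note that $\xi^-(a)\in S_{C\sigma}(h')$. By \eqref{eq:slice} there are $O(\sigma^{-\gamma}F_{C\sigma}(h'))$ possible cells $I'$. Sum (1) over these, over the $O(\sigma^{-q})$ cells of $L$, and over $I$. Finally, (3) follows from Corollary \ref{cor:compare}.
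\end{proof}

We call $h$ \emph{$\sigma$-regular} if it has these three properties. The constants in the definition of an edge are taken large enough for the finitely many uses below, all of which depend only on $\Gamma_1$ and $\Gamma_2$.

\section{Spread orbits and the main technical theorem}\label{sec:spread}
For $g\in G$, let $\Orb(g)=\Gamma_2g\Gamma_1$. Let $\Orb_\rho(g)$ be the open $\rho$-neighborhood of $\Orb(g)\cap\Omega_0$.

\begin{lemma}\label{lem:spread}
There exists $c_0>0$ such that for all small $\sigma$, if $h\in\Omega$ is $\sigma$-regular and $F_\tau(h)\ge\sigma^{1/2}$, then $\int_{\Orb_\sigma(h)}F^2>c_0$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the sum of $F_\sigma(b^{-1}ha)$ over the $T$-edges at $h$ with endpoint in $\Omega_0$. Lemma \ref{lem:cover}(2) and Proposition \ref{prop:regular}(3) give $\Sigma\gtrsim T^\gamma(F_{C\tau}(h)+\sigma)$. Applying Proposition \ref{prop:regular}(2) at the points of a maximal $\sigma$-separated subset of $\Orb(h)\cap\Omega_0$ gives
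\[
\Sigma\lesssim T^\gamma(F_{C\tau}(h)+\sigma)\int_{\Orb_\sigma(h)}F_{C'\sigma}^2.
\]
The lemma follows since $F_{C'\sigma}\to F$ in $L^2$.
\end{proof}

Fix this $c_0$.

\begin{definition}[Spread]
An element $g\in G$ is \emph{$\rho$-spread} if $\int_{\Orb_\rho(g)}F^2>c_0$.
\end{definition}

This condition is open, because it is witnessed by finitely many points of the orbit.

\begin{theorem}\label{thm:tech}
There exists $\rho_0\in(0,1)$ such that if $\rho\le\rho_0$ and $g\notin\I$ is $\rho$-spread, then $g$ is $\rho^2$-spread.
\end{theorem}

\begin{proof}[Proof that Theorem \ref{thm:tech} implies Theorem \ref{thm:main}]
If $g\notin\I$, then $\int_{\Orb_\rho(g)}F^2\to0$ as $\rho\to0$ by \eqref{eq:finite}. By iterating Theorem \ref{thm:tech}, every $\rho$-spread element with $\rho\le\rho_0$ lies in $\I$, and hence in its interior.

Let $g\in\I$. The set $\I$ is invariant under $g\mapsto b^{-1}ga$, so by the construction in Lemma \ref{lem:cover}(1) we may assume that $\|g\|\le C_0$. Let $\chi\ge0$ be a smooth function supported near $g$ with $\chi(g)>0$. The density at $y$ of the image of $\chi\,dh$ under $h\mapsto hx$ is continuous in $(x,y)$, and is positive at some point of $\Lambda_1\times\Lambda_2$. Hence $\int\chi F=\lim\int\chi F_\rho>0$. For small $\sigma$, the support of $\chi$ therefore contains a $\sigma$-regular $h$ with $F_\tau(h)\ge\sigma^{1/2}$. By Lemma \ref{lem:spread}, $h$ is an interior point of $\I$.
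\end{proof}

\begin{proof}[Proof that Theorem \ref{thm:main} implies Theorem \ref{thm:sum}]
Since $-\Lambda_1$ is the limit set of a conjugate of $\Gamma_1$, it suffices to treat $\Lambda_2-\Lambda_1=\{w:n_w\in\I\}$.

Let $x_i\in\Lambda_i$, and let $y_i\in G$ satisfy $y_i\infty\in\Lambda_i$. We claim that for all large $T$ there are $g_i\in\Gamma_i$ and $w_i$ close to $x_i$ such that $g_in_{w_i}D_T$ is close to $y_i$. As $n_wD_Tn_v=n_{w+v/T}D_T$, we may assume that $y_i0\in\Lambda_i$. Choose $\bar n$ with $n_{x_i}\bar n\infty\in\Lambda_i$. By mixing, there are $g_i$ and a frame $n_{w_i}l\bar n'$ close to $n_{x_i}\bar n$ such that $g_in_{w_i}l\bar n'D_T$ is close to $y_i$. Both $l$ and $D_T^{-1}\bar n'D_T$ are close to $e$, which proves the claim.

Now let $h$ be an interior point of $\I$. Choose $y_1$ with $y_1\infty\in\Lambda_1\cap h^{-1}\Lambda_2$, and put $y_2=hy_1$. Using the claim with a common $T$, we find that $g_2n_{w_2-w_1}g_1^{-1}$ is close to $h$. So $w_2-w_1$ is an interior point of $\Lambda_2-\Lambda_1$, as close as we wish to $x_2-x_1$.
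\end{proof}

\section{Non-concentration property for intersections}\label{sec:ncp}
From now on $R$ is a large parameter, $Q=\log^2R$, and $o(1)$ refers to $R\to\infty$. Fix nested partitions of $G$, the $n$th consisting of cells comparable to balls of radius $2^{-n}$. For $u\ge0$, let $[h]_u$ be the cell of level $\lceil u\log_2R\rceil$ containing $h$; we say that it has \emph{scale} $u$. For a cell $\cC$ of scale $1$, let $E(\cC)$ be the set of all $R$-edges at points of $\cC$. For $e=(a,b)$, put $\xi_e=\xi^+(a)$.

\begin{proposition}[NCP]\label{prop:ncp}
Apart from cells of total measure $o(1)$, every cell $\cC$ of scale $1$ meeting $\Omega$ satisfies $\#E(\cC)\le R^{\gamma+o(1)}$ and the following. If $P$ is a polynomial on $(S^d)^m$ with $\sup|P|=1$, and $\rho\in[1/R,1]$, then
\[
\#\{(e^1,\dots,e^m)\in E(\cC)^m:|P(\xi_{e^1},\dots,\xi_{e^m})|\le\rho\}\le R^{m\gamma+o(1)}\rho^{\varkappa}.
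\]
Here $\varkappa>0$ and the rate of the last $o(1)$ depend only on $m$, $\deg P$ and the groups.
\end{proposition}

\begin{proof}
\emph{Step 1: smooth hypersurfaces.} Let $h$ be $\sigma$-regular, with $\tau,T$ as in \eqref{eq:scales}. Let $f$ be a function on $S^d$ with $\|f\|_{C^2}\lesssim1$, and let
\[
Y=\{x:|f(x)|\lesssim\sigma/T,\ |\nabla f(x)|\gtrsim\sigma^{1/2}\}.
\]
We claim that the number of balls of radius $\sigma/T$ needed to cover $Y\cap S_{C\sigma/T}(h)$ is
\begin{equation}\label{eq:hyper}
\lesssim(T/\sigma)^\gamma\sigma^{s/4}(F_{C\tau}(h)+1).
\end{equation}

Apply Lemma \ref{lem:cover}(1) to limit points near a point $x$ of this set. We get a $T$-edge $(a,b)$ such that $x=ak'_{I'}z$, where $|z|\lesssim1$ and $k'_{I'}z\in S_{C'\sigma}(b^{-1}ha)$. By \eqref{eq:bruhat},
\[
k_I^{-1}x=w_a+T^{-1}l_az+O(\sigma/T).
\]
On $Y\cap I^*$, the direction of $\nabla f$ in the chart $k_I^{-1}$ is within $O(\sigma^{1/2})$ of a fixed unit vector $\nu_I$. By Taylor's formula, any two points $z,z'$ arising from the same edge satisfy
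\begin{equation}\label{eq:slab}
|\langle\nu_I,l_a(z-z')\rangle|\lesssim\sigma^{1/2}.
\end{equation}

Fix $I$, $I'$ and a ball $B(h',\sigma)$ containing the endpoint. Let $Z$ be a maximal $\sigma$-separated subset of $\{|z|\le C\}\cap k_{I'}'^{-1}S_{C\sigma}(h')$. Let $\pi(l)$ be the number of pairs in $Z$ satisfying \eqref{eq:slab} with $l$ in place of $l_a$. An edge contributes $O(\pi(l_a)^{1/2})$ balls to the cover. A pair with $|z-z'|\ge\sigma^{1/4}$ satisfies \eqref{eq:slab} for a proportion $O(\sigma^{1/4})$ of the cells of $L$. By \eqref{eq:slice}, the average of $\pi$ over these cells is $O(\sigma^{-2\gamma}\mathcal H(h'))$, where
\[
\mathcal H=\sigma^{1/4}\E_{C\sigma,2}+\E_{C\sigma,C\sigma^{1/4}}.
\]
By Lemma \ref{lem:L2}, $\int\mathcal H\lesssim\sigma^{s/2}$. The bound in Proposition \ref{prop:regular}(1) is the same for all cells of $L$; this is where holonomy is essential. We sum over those cells with the Cauchy--Schwarz inequality, and then over $I'$, $I$ and the balls $B(h',\sigma)$. The total is
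\[
\lesssim(T/\sigma)^\gamma(F_{C\tau}(h)+1)\int F_{C\sigma}\mathcal H^{1/2},
\]
with larger constants in $\mathcal H$. This proves \eqref{eq:hyper}.

\emph{Step 2: the cells.} Consider the following conditions on $h$:
\begin{itemize}
\item $F_{C/R}(h)\le Q$, and $\E_{C/R,Cr}(h)\le Qr^\gamma$ for all dyadic $r\in[1/R,1]$;
\item for all dyadic $\sigma\le1/Q$ with $\sigma/T\ge1/R$, the point $h$ is $\sigma$-regular and $F_{C\tau}(h)\le Q$.
\end{itemize}
They fail on a set of measure $O(\log R/Q)=o(1)$. Let $\cC$ contain a point $h$ at which they hold. The points $\xi_e$, $e\in E(\cC)$, lie in $S_{C/R}(h)$, with $O(1)$ of them in each ball of radius $1/R$. Thus $\#E(\cC)\lesssim QR^\gamma$, and there are $O(QR^{2\gamma}(\sigma/T)^\gamma)$ pairs of them at distance at most $2\sigma/T$. By \eqref{eq:hyper} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:Y}
\#\{e\in E(\cC):\xi_e\in Y\}\lesssim Q^2R^\gamma\sigma^{s/8}
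\end{equation}
for all dyadic $\sigma$ with $\sigma/T\ge1/R$. (This is trivial for $\sigma>1/Q$.)

\emph{Step 3: polynomials.} Let $m=1$; we may assume that $\rho$ is small. We differentiate along a basis of the rotation fields of $S^d$. By compactness, at each point some derivative of $P$ of bounded order has absolute value $\gtrsim1$. Put $\rho_p=\rho^{(2A+2)^{-p}}$. If $|P(x)|\le\rho$, let $p\ge1$ be the least order for which some derivative at $x$ exceeds $\rho_p$ in absolute value. Then a derivative $f$ of order $p-1$ satisfies $|f(x)|\le\rho_{p-1}$ and $|\nabla f(x)|\gtrsim\rho_p$. So $x$ lies in one of $O(1)$ sets $Y$ with $\sigma\asymp\rho_p^2$, and \eqref{eq:Y} applies.

For $m>1$, expand $P$ in a basis of polynomials in the last variable. Some coefficient has supremum $\gtrsim1$. Apply induction to the tuples where this coefficient is at most $\rho^{1/2}$ in absolute value, and the case $m=1$ to the others.
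\end{proof}

The cells provided by Proposition \ref{prop:ncp} will be called \emph{good}.

\section{Entropy growth}\label{sec:entropy}
Let $\mathcal N_\delta$ denote the covering number by balls of radius $\delta$, and $\pi_V$ the orthogonal projection to $V$. For subspaces $V,W\subset\R^N$ of complementary dimensions, let $d_\angle(V,W)$ be the absolute value of the determinant formed by orthonormal bases of $V$ and $W$. We use He's extension of Bourgain's projection theorem \cite{Bou10}.

\begin{theorem}[{\cite[Theorem 1]{He20}}]\label{thm:He}
Given an integer $0<r<N$, $\alpha\in(0,N)$ and $\kappa>0$, there exists $\epsilon>0$ such that the following holds for small $\delta$. Let $X\subset B(0,1)\subset\R^N$, and let $\vartheta$ be a probability measure on $r$-dimensional subspaces. Suppose that $\delta^{-\alpha+\epsilon}\le\mathcal N_\delta(X)\le\delta^{-\alpha-\epsilon}$, and that for all $\rho\ge\delta$, all $x$, and all $W$ of dimension $N-r$,
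\[
\mathcal N_\delta(X\cap B(x,\rho))\le\delta^{-\epsilon}\rho^\kappa\mathcal N_\delta(X),\qquad\vartheta\{V:d_\angle(V,W)\le\rho\}\le\delta^{-\epsilon}\rho^\kappa.
\]
Then for all $V$ outside a set of $\vartheta$-measure at most $\delta^\epsilon$, every $X'\subset X$ with $\mathcal N_\delta(X')\ge\delta^\epsilon\mathcal N_\delta(X)$ satisfies $\mathcal N_\delta(\pi_VX')\ge\delta^{-r\alpha/N-\epsilon}$.
\end{theorem}

By compactness, $\epsilon$ can be taken uniform for $\alpha$ in a compact subinterval of $(0,N)$.

\begin{definition}[Path]
A \emph{path} of length $j$ consists of $h_0\in\Omega$ and pairs $e_i=(a_i,b_i)$, $1\le i\le j$, such that $R\le\|a_i\|\le C_0R$, the \emph{vertices} $h_i=b_i^{-1}h_{i-1}a_i$ lie in $\Omega$, and $|\xi^+(a_{i+1})-\xi^-(a_i)|\ge\theta_0$ for $i<j$. It is \emph{good} if all the cells $[h_i]_1$ are good.
\end{definition}

For fixed $j$, the points $a_1\cdots a_io$ lie within bounded distance of a geodesic. So $(a_1\cdots a_j,b_1\cdots b_j)$ is an $R^j$-edge at $h_0$, and it comes from $O(1)$ paths starting at $h_0$. These constants depend on $j$.

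Let $H$ denote Shannon entropy divided by $\log R$. We will often use the following consequence of the bound of entropy by the logarithm of cardinality, for variables with $R^{O(1)}$ values.
\begin{itemize}
\item[$(\star)$] Suppose that $H(X|Z)\ge\alpha-o(1)$, and that with probability $1-o(1)$ the variable $X$ lies in a set of size $R^{\alpha+o(1)}$ determined by $Z$. Then for fixed $\eta>0$, it lies with probability $o(1)$ in any set of size at most $R^{\alpha-\eta}$ determined by $Z$.
\end{itemize}

Along a sequence $R\to\infty$, a random configuration $h$ has \emph{profile} $f$ if, locally uniformly in $u$, the variable $[h]_u$ takes at most $R^{f(u)+o(1)}$ values, each with probability at most $R^{-f(u)+o(1)}$. Then $H([h]_u)\to f(u)$, and $f$ is nonnegative, nondecreasing and $N$-Lipschitz. Put
\[
\mathsf Af(u)=\tfrac dNf(u-1)+\bigl(1-\tfrac{2d}N\bigr)f(u)+\tfrac dNf(u+1).
\]

\begin{proposition}\label{prop:entropy}
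For every $\kappa\in(0,1)$ there exists $\epsilon=\epsilon(\kappa)\in(0,1)$ with the following property. Consider, along a sequence $R\to\infty$, finitely supported random good paths of a fixed length $j$. Suppose that $H(e_1,\dots,e_j|h_0)\ge\gamma j-o(1)$ and that each $h_i$ has a profile $f_i$. Then for all $i<j$ and $u\ge3$:
\begin{enumerate}
\item $f_{i+1}(u)\ge\mathsf Af_i(u)$;
\item $f_{i+1}(u)\ge\mathsf Af_i(u)+\epsilon$, provided that $f_i(u+1)-f_i(u)\le N-\kappa+\epsilon$ and $f_i(u+t)-f_i(u)\ge\kappa t-\epsilon$ for all $t\in[0,1]$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $h=h_i$, $h'=h_{i+1}$, $e=e_{i+1}=(a,b)$ and $f=f_i$. We omit terms $o(1)$ from entropy inequalities. Since the cells are good, $H(e|[h]_1)\le\gamma$ and $H(e|[h']_1)\le\gamma$. The first bound holds at every step, so the hypothesis and the chain rule give $H(e|h)\ge\gamma$.

\emph{Step 1: reduction to projections.} The pair $([h']_u,e)$ determines $[h]_{u-1}$ up to $O(1)$ choices. Hence
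\begin{equation}\label{eq:chain}
H([h']_u)\ge H([h']_u,e)-\gamma\ge f(u-1)+H\bigl([h']_u\,\big|\,[h]_{u-1},e\bigr).
\end{equation}
Choose a point $h_\cC$ in each cell. For $w\in\{u-1,u\}$ and $\cC=[h]_w$, write $h=h_\cC\exp(R^{-w}v_w)$ with $v_w\in\g$ bounded. Then
\[
h'=b^{-1}h_\cC a\,\exp(R^{-w}\Ad(a^{-1})v_w).
\]

View $\g$ as the conformal vector fields on $S^d$. Let $V_1(\xi)\subset V_2(\xi)\subset\g^*$ consist of the functionals which depend only on the value, respectively the $1$-jet, of a field at $\xi$. Their dimensions are $d$ and $N-d$. For $V\subset\g^*$, let $\langle v|V\rangle$ be the restriction of $v$ to $V$, discretized at scale $1/R$. The operator $\Ad(D_R^{-1})$ multiplies the constant, linear and quadratic parts of a field by $R$, $1$ and $R^{-1}$. So, up to $O(1)$ choices:
\begin{itemize}
\item $\langle v_{u-1}|V_2(\xi_e)\rangle$ is determined by $([h']_u,[h]_{u-1},e)$, and also by $([h]_u,e)$;
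\item $\langle v_u|V_1(\xi_e)\rangle$ is determined by $([h']_u,[h]_u,e)$.
\end{itemize}
By the chain rule, the last term of \eqref{eq:chain} is at least
\begin{equation}\label{eq:two}
H\bigl(\langle v_{u-1}|V_2(\xi_e)\rangle\,\big|\,[h]_{u-1},e\bigr)+H\bigl(\langle v_u|V_1(\xi_e)\rangle\,\big|\,[h]_u,e\bigr).
\end{equation}

\emph{Step 2: projections do not lose entropy.} Fix $w\in\{u-1,u\}$. Put $\cC=[h]_w$, $v=v_w$, $E=E([h]_1)$ and $\Delta=f(w+1)-f(w)$. Let $e^1,e^2,\dots$ be copies of $e$ which are conditionally independent given $h$. Write $\xi^p=\xi_{e^p}$ and $\mathbf e=(e^1,\dots,e^m)$. Then
\[
m\gamma\le H(\mathbf e|h)\le H(\mathbf e|\cC)\le m\gamma.
\]
So the mutual information of $h$ and $\mathbf e$ given $\cC$ is $o(1)$. Moreover, by $(\star)$ and Proposition \ref{prop:ncp}, for every nonzero polynomial $P$ on $(S^d)^m$ and every $\eta>0$,
\begin{equation}\label{eq:generic}
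|P(\xi^1,\dots,\xi^m)|\ge R^{-\eta}\quad\text{with probability }1-o(1).
\end{equation}

Call a \emph{family} any subspace $V(\xi^1,\dots,\xi^m)$ built from the $V_1(\xi^p)$ and $V_2(\xi^p)$ by finitely many sums and intersections. On a nonempty Zariski open set, a family has constant dimension and is a rational $G$-equivariant map. Passing to a subsequence, define its \emph{excess}
\[
x(V)=\lim H(\langle v|V\rangle\,|\,\cC,\mathbf e)-\frac{\dim V}N\Delta.
\]
It does not change when we permute the variables, or add unused ones, by the bound on mutual information. It vanishes in dimensions $0$ and $N$. For any two families,
\begin{equation}\label{eq:submod}
x(V+V')+x(V\cap V')\le x(V)+x(V').
\end{equation}
Indeed, each of $\langle v|V\rangle$ and $\langle v|V'\rangle$ determines $\langle v|V\cap V'\rangle$ up to $O(1)$ choices. By Cramer's rule and \eqref{eq:generic}, with probability $1-o(1)$ they jointly determine $\langle v|V+V'\rangle$ up to $R^{O(\eta)}$ choices. So \eqref{eq:submod} follows from the submodularity of entropy.

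We claim that $x(V)\ge0$ for all families. Suppose that the infimum $x_*$ is negative. Let $r$ be the largest dimension in which the infimum equals $x_*$, so that $0<r<N$. Take $V$ of dimension $r$ with $x(V)<x_*+\eta$, and let $V'$ be a copy of $V$ in new variables. Since $\g$ is simple, $V$ is not constant, and so $\dim(V+V')>r$. But \eqref{eq:submod} gives $x(V+V')<x_*+2\eta$, which is impossible for small $\eta$.

The claim, \eqref{eq:chain} and \eqref{eq:two} prove (1). They also reduce (2) to a lower bound for $x(V_1)$ when $w=u$.

\emph{Step 3: a transverse family.} We find a family $V$, of dimension $r\in\{1,2\}$, such that $x(V)\le7x(V_1)$ and
\begin{equation}\label{eq:transverse}
d_\angle(V,W)\gtrsim|P_W(\xi^1,\dots,\xi^m)|\quad\text{for all $W$ of dimension $N-r$},
\end{equation}
where $P_W$ is a polynomial of bounded degree with $\sup|P_W|\gtrsim1$. To obtain $P_W$, pair a polynomial Pl\"ucker vector of $V$ with a unit Pl\"ucker vector of $W$. By compactness, it suffices to check that $P_W$ never vanishes identically.

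If $d=2$, take $V=V_1(\xi^1)$. The annihilator of $W$ is spanned by two holomorphic vector fields which are independent over $\R$. If $P_W$ vanished identically, their ratio would be a real valued meromorphic function, hence a real constant. This is impossible.

If $d\ge3$, write $V^p=V_1(\xi^p)$ and take
\[
V=V^4\cap(V^1+V^2+V^3)\cap(V^1+V^2+V^5).
\]
To compute its dimension, normalize $\xi^1=\infty$ and $\xi^2=0$. Then $V^1+V^2+V^3$ is the annihilator of the infinitesimal rotations about the line $\R\xi^3$. Its intersection with $V^4\cong\R^d$ is the plane spanned by $\xi^3$ and $\xi^4$. Likewise, the last factor cuts out the plane spanned by $\xi^5$ and $\xi^4$. So $V$ is generically a line. These lines span a $G$-invariant subspace, which must be $\g^*$, so $P_W$ does not vanish identically. Finally, $x(V)\le7x(V_1)$ by \eqref{eq:submod} and Step 2.

\emph{Step 4: the gain.} Let $w=u$, and assume the conditions in (2) with $\epsilon\le\kappa/2$. Then $\kappa/2\le\Delta\le N-\kappa/2$. Let $\eta\to0$ sufficiently slowly, and call a cell of scale $t\in\{u,u+1\}$ \emph{heavy} if it has probability at least $R^{-f(t)-\eta}$. With probability $1-o(1)$, the cells $[h]_{u+1}$ and $\cC$ are heavy, at least half of the mass of $\cC$ lies in heavy subcells, and $\#E\ge R^{\gamma-\eta}$.

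For such a $\cC$, choose a value of $v$ in each heavy subcell, and let $X_\cC\subset\g$ be the resulting set. By the definition of a profile, $\#X_\cC=R^{\Delta+o(1)}$. For $t\in[0,1]$, a ball of radius $R^{-t}$ contains at most
\[
R^{f(u+1)-f(u+t)+o(1)}\le R^{-\kappa t+\epsilon+o(1)}\#X_\cC
\]
of its points. Let $\vartheta$ be the image under $V$ of the uniform measure on $E^m$, with any convention at degenerate tuples. By \eqref{eq:transverse} and Proposition \ref{prop:ncp}, it satisfies the hypothesis of Theorem \ref{thm:He} with a fixed exponent. Thus, if $\epsilon$ is small, that theorem applies to $X_\cC$ (rescaled by a constant) with $\delta\asymp1/R$, $\alpha=\Delta$, and an exponent $\epsilon_1>0$ which depends only on $\kappa$ and the groups.

By $(\star)$, the subspace $V(\xi^1,\dots,\xi^m)$ is exceptional with probability $o(1)$. Suppose that it is not. Call a value of $\langle v|V\rangle$ \emph{popular} if its probability given $(\cC,\mathbf e)$ is at least $R^{-r\Delta/N-\epsilon_1/2}$. There are at most $R^{r\Delta/N+\epsilon_1/2}$ popular values. So only $O(R^{-\epsilon_1}\#X_\cC)$ points of $X_\cC$ project within $O(1/R)$ of them. Since $H([h]_{u+1}|\cC,\mathbf e)\ge\Delta$, another use of $(\star)$ shows that $\langle v|V\rangle$ is popular with probability $o(1)$. Therefore $x(V)\ge\epsilon_1/2$ and $x(V_1)\ge\epsilon_1/14$. This proves (2) once $\epsilon\le\epsilon_1/14$.
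\end{proof}

\section{Preliminary lemmas and constants}\label{sec:const}
The first lemma shows that entropy travels from fine scales to coarse scales, where it has almost full slope. Given $\kappa$, put $\epsilon=\epsilon(\kappa)$, $c=\epsilon/N^2$ and $\theta=c\kappa$.

\begin{lemma}\label{lem:barrier}
Let $f_0,\dots,f_j\ge0$ satisfy the two conclusions of Proposition \ref{prop:entropy}. Let $p_0\ge\dots\ge p_j\ge3$ satisfy $p_i-p_{i+1}\le c/2$, and let $W\ge\max(N/\theta,2\theta j)$. If $f_0(u)\ge\min(N(u-p_0),2NW)$ for all $u\ge0$, then
\[
f_j(u)\ge(N-\kappa)(u-p_j)\qquad\text{for all }0\le u\le p_j+W/2.
\]
\end{lemma}

\begin{proof}
Let $\varphi$ be the concave $C^1$ function which equals $(N-\kappa)u$ for $u\le W$, then has second derivative $-\theta$ until its slope is zero, and is constant afterwards. It is bounded above by $2NW$. Put
\[
\varphi_i(u)=\varphi\Bigl(u-p_i+\frac{2\theta i}{N-\kappa}\Bigr)-2\theta i.
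\]
Then $\varphi_i(u)\le(N-\kappa)(u-p_i)$, with equality for $u\le p_i+W/2$. We show by induction that $f_i\ge\varphi_i$. This holds for $i=0$, and it is trivial for $u<3$. Let $u\ge3$. We have
\[
\varphi_{i+1}(u)\le\varphi_i(u)+c\varphi_i'(u)-2\theta,\qquad\mathsf A\varphi_i(u)\ge\varphi_i(u)-\theta/3.
\]

If $\varphi_i'(u+1)<\kappa$, then $\varphi_i'(u)<\kappa+\theta$. So $\varphi_{i+1}(u)\le\varphi_i(u)-\theta/2\le\mathsf Af_i(u)\le f_{i+1}(u)$.

Otherwise $\kappa\le\varphi_i'\le N-\kappa$ on $[u,u+1]$. If $f_i-\varphi_i\ge\epsilon$ at $u$ or at $u+1$, we use conclusion (1). If not, the conditions of conclusion (2) are met. In both cases,
\[
f_{i+1}(u)\ge\mathsf A\varphi_i(u)+\epsilon/N\ge\varphi_i(u)-\theta+Nc\ge\varphi_{i+1}(u).\qedhere
\]
\end{proof}

We now fix the constants. Fix $m_0\in\mathbb N$ such that $\alpha^{m_0}$ has translation length at least $2$ for all $\alpha\in\Gamma_1\setminus\{e\}$. Fix $\kappa_0=s/(4A+4)$ and an integer $u_0\ge12N/\kappa_0$. For an integer $U\ge1$, put
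\begin{align*}
U'&=2(A+1)U,& J_0&=\lceil4NU'/\gamma\rceil,& u_1&=U+\gamma J_0+1,\\
u_2&=u_1+3m_0J_0+1,& u_3&=u_2+2J_0+1,& J&=J_0+\lceil2u_3/c\rceil.
\end{align*}
The first five numbers are $O(U)$, and $2\theta J\le2\kappa(J_0+2u_3+1)$. So we can fix $\kappa\le\kappa_0/4$ such that
\begin{equation}\label{eq:erosion}
2\theta J\le U/2\qquad\text{for every }U.
\end{equation}
This fixes $\epsilon$, $c$ and $\theta$. Finally, fix $U\ge\max(2N/\theta,4(A+1)u_0)$. Implied constants may now depend on all these numbers. The constant $c_0$ does not.

The second lemma takes the place of a closing lemma. Call $h$ \emph{resonant} if there is $(\alpha,\beta)\in\Gamma_1\times\Gamma_2$, different from $(e,e)$, with $\|\alpha\|\le R^{3J_0}$ and $\dist(\beta^{-1}h\alpha,h)\le R^{-u_2}$.

\begin{lemma}\label{lem:inject}
Let $R$ be large, $g\notin\I$ and $h\in\Orb(g)\cap\Omega_0$. Then $\Orb(g)\cap B(h,R^{-U})$ contains either
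\begin{enumerate}
\item $\lfloor R^{\gamma J_0}\rfloor$ points which are $R^{-u_1}$-separated, or
\item a point which is not resonant.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the shells $2iR^{-u_1}\le\dist(\cdot,h)<(2i+1)R^{-u_1}$ for $1\le i\le R^{\gamma J_0}$. They lie in $B(h,R^{-U})$. If all of them meet $\Orb(g)$, then (1) holds. Otherwise, let $X$ be the part of $\Orb(g)$ enclosed by an empty shell. It contains $h$, and it contains every point of $\Orb(g)$ within $R^{-u_1}$ of one of its points. By \eqref{eq:finite}, we can choose $(a,b)$ with $\tilde h=b^{-1}ga\in X$ and $\|a\|$ maximal.

Suppose that $\tilde h$ is resonant, with witness $(\alpha,\beta)$. Then $\alpha\ne e$, since $\Gamma_2$ is discrete. The two points $\beta^{\mp m_0}\tilde h\alpha^{\pm m_0}$ are within $O(R^{3m_0J_0-u_2})$ of $\tilde h$, so they lie in $X$. We show that one of $\|a\alpha^{\pm m_0}\|$ exceeds $\|a\|$, which is a contradiction.

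Use the hyperboloid model, with $\langle z,x\rangle=\cosh\dist(z,x)$. Decompose vectors as $x=x_\parallel+x_\perp$, where $x_\parallel$ lies in the plane spanned by the axis of $\alpha$. For points of the hyperboloid, $\langle z_\parallel,x_\parallel\rangle>|z_\perp||x_\perp|$. If $\ell\ge2$ is the translation length of $\alpha^{m_0}$, then
\[
\langle z,(\alpha^{m_0}+\alpha^{-m_0}-2)x\rangle\ge(2\cosh\ell-2)\langle z_\parallel,x_\parallel\rangle-4|z_\perp||x_\perp|>0.
\]
It remains to take $z=a^{-1}o$ and $x=o$.
\end{proof}

\section{Proof of Theorem \ref{thm:tech}}\label{sec:proof}
Let $g\notin\I$ be $\rho$-spread. Put $R=\rho^{-1/U}$ and $\sigma=R^{-u_0}$, with $\tau$ and $T=R^{Au_0}$ as in \eqref{eq:scales}. All estimates below are uniform in $g$.

\subsection{The measure on paths}
Take a maximal $\rho$-separated subset of $\Orb(g)\cap\Omega_0$. For each of its points, distribute the mass $\rho^N$ equally over the point or points given by Lemma \ref{lem:inject}. Let $\nu$ be the sum of these measures. It is supported on $\Orb(g)\cap\Omega$, and
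\begin{equation}\label{eq:nu}
\nu(B(h,\rho))\lesssim\rho^N\text{ for all }h,\qquad\int F_\sigma\,d\nu\gtrsim\int_{\Orb_\rho(g)}F_{\sigma/2}\gtrsim1.
\end{equation}
For the last inequality, truncating $F\in L^2$ shows that $\int_{\Orb_\rho(g)}F\gtrsim1$, and $F_{\sigma/2}\to F$. Give a path of length $j$ the \emph{weight} $\nu(\{h_0\})R^{-\gamma j}$.

A set is \emph{thin at scale $u$} if it is covered by $R^{(N-\kappa_0)u}$ balls of radius $R^{-u}$.

\begin{lemma}\label{lem:thin}
Let $R$ be large, $j\le J$, and let $u\ge u_0$ be an integer. Suppose that $u\le U/4$, or that $j=J$ and $u\le U'$. If $\Theta$ is thin at scale $u$, then the good paths of length $j$ ending in $\Theta$ have total weight at most $Q^{-2}$.
\end{lemma}

\begin{proof}
Suppose that this fails along a sequence $R\to\infty$, with $g$ and $\Theta$ allowed to vary. Restrict to the offending paths whose starting points come from one of the two alternatives of Lemma \ref{lem:inject}, keeping at least half of the weight.

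We next arrange that profiles exist. Given finitely many rational $t$, sort the paths by the dyadic sizes of the weights of their cells $[h_i]_t$, and keep the heaviest class. This loses a power of $\log R$. Within that class, each of these variables takes at most $R^{\alpha+o(1)}$ values, each of weight at most $R^{-\alpha+o(1)}$, for some $\alpha$. Let the finite set increase slowly to all positive rationals, pass to a subsequence, and normalize. We obtain random good paths with profiles $f_0,\dots,f_j$, whose probabilities are at most $R^{o(1)}$ times their weights. It follows that
\[
H(e_1,\dots,e_j|h_0)\ge\gamma j-o(1),\qquad f_0(t)\ge N\min(t,U),\qquad f_j(u)\le(N-\kappa_0)u.
\]
So Proposition \ref{prop:entropy} applies. Since $u\ge12N/\kappa_0$, we will have a contradiction once we show that
\begin{equation}\label{eq:goal}
f_j(u)\ge(N-\kappa)(u-3).
\end{equation}

If $u\le U/4$, this follows from Lemma \ref{lem:barrier} with $p_i=3$ and $W=U/2$, by \eqref{eq:erosion}.

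Let $j=J$ and $u\le U'$. We claim that $f_{J_0}(u_3)\ge\gamma J_0$. In the first alternative, $f_0(u_1)\ge\gamma J_0$, and $f_{i+1}(t+1)\ge f_i(t)$ for $t\ge2$ by Proposition \ref{prop:entropy}(1). In the second, $h_0$ is not resonant. If two distinct $R^{J_0}$-edges $(a,b)$ and $(a',b')$ at $h_0$ had endpoints in the same cell of scale $u_3$, then $(aa'^{-1},bb'^{-1})$ would make it resonant. So $h_0$ and $[h_{J_0}]_{u_3}$ determine $e_1,\dots,e_{J_0}$ up to $O(1)$ choices. Each later step has conditional entropy at most $\gamma+o(1)$, so these edges have entropy at least $\gamma J_0-o(1)$ given $h_0$. This proves the claim.

Now apply Lemma \ref{lem:barrier} to $f_{J_0},\dots,f_J$, with $W=2U'$ and with $p_i$ decreasing from $u_3$ to $3$. Its hypotheses hold because $\gamma J_0\ge2NW$, and it gives \eqref{eq:goal}.
\end{proof}

\subsection{Upper bounds}
Let $\mathcal B$ be the union of the cells of scale $u_0$ meeting $\Omega$ which do not lie in a good cell, or on which $\sup F_\sigma>Q$. By Proposition \ref{prop:ncp} and Lemma \ref{lem:L2}, the $C\sigma$-neighborhood of $\mathcal B$ has measure $o(1)$.

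Let $\Theta$ be the set of $h\in\Omega$ at which one of the following fails:
\begin{enumerate}
\item[(a)] $h$ is $\sigma$-regular;
\item[(b)] $F_{C\tau}(h)\lesssim F_\sigma(h)+1$;
\item[(c)] $F_\sigma(h;Y)\lesssim F_{c_1\sigma/R}(h;Y)+1/R$ for $Y=S^d$ and for each of the finitely many sets $Y(a)$.
\end{enumerate}
By Proposition \ref{prop:regular}, Corollary \ref{cor:compare} and the choice of $\kappa_0$ and $u_0$, the three exceptional sets are thin at the scales $(A+1)u_0$, $A_1u_0$ and $u_0+1$. All these scales are at most $U/4$.

Let $\omega_j$ be the weight restricted to the paths of length $j$ with no vertex in $\mathcal B\cup\Theta$. Define $\omega_j^+$ in the same way, but with no condition on the last vertex. Thus $\omega_0^+=\nu$.

\begin{lemma}\label{lem:upper}
For each $j\le J$ there is $G_j\ge0$ with $\|G_j\|_{L^2}\lesssim1$ such that
\[
\omega_j^+\{h_j\in B(h',\sigma)\}\lesssim\int_{B(h',2\sigma)}G_j\qquad\text{for all }h'\in\Omega.
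\]
Consequently $\int(F_\sigma(h_j)+1)\,d\omega_j^+\lesssim1$ and $\int_{h_j\in\mathcal B\cup\Theta}F_\sigma(h_j)\,d\omega_j^+=o(1)$.
\end{lemma}

\begin{proof}
We first derive the consequences. The first follows from the Cauchy--Schwarz inequality. The contribution of $\mathcal B$ is $o(1)$ by the same inequality and the uniform integrability of $F_{C\sigma}^2$. Paths ending in $\Theta\setminus\mathcal B$ are good, so they contribute $O(Q\cdot Q^{-2})$ by Lemma \ref{lem:thin}.

We construct $G_j$ by induction, starting with $G_0=1$. Let $0<j<Au_0$, and let $(a,b)$ be the product of the edges of a path. Since $\rho R^j=o(\sigma)$, the $\rho$-neighborhood of $bB(h',\sigma)a^{-1}$ lies in $bB(h',2\sigma)a^{-1}$. By \eqref{eq:nu} and the invariance of Haar measure, $\nu(bB(h',\sigma)a^{-1})$ is bounded by a constant times the measure of the set of points of $B(h',2\sigma)$ at which $(a^{-1},b^{-1})$ is an $R^j$-edge. Summing over $(a,b)$, we can take $G_j=F_{CR^{-j}}$.

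Let $j\ge Au_0$ and $i=j-Au_0$. The last $Au_0$ steps of a path form a $T$-edge at $h_i\notin\Theta$. By (a), (b) and Proposition \ref{prop:regular}(2),
\[
\omega_j^+\{h_j\in B(h',\sigma)\}\lesssim\sigma^NF_{C\sigma}(h')\int(F_\sigma(h_i)+1)\,d\omega_i.
\]
The integral is $O(1)$ by induction, so we can take $G_j=F_{C'\sigma}$.
\end{proof}

\subsection{Lower bounds and the end of the proof}
For a path of length $j\ge1$, put $\Phi=F_\sigma(h_j;Y(a_j))$. For $j=0$, put $\Phi=F_\sigma(h_0)$. The set $Y(a_j)$ is at distance at least $2\theta_0$ from $\xi^-(a_j)$. So the edges in Lemma \ref{lem:cover}(2), applied with $R$, $\sigma$ and $Y=Y(a_j)$ (or $Y=S^d$ if $j=0$), extend the path. With (c) and Lemma \ref{lem:upper}, we obtain
\[
\int\Phi\,d\omega_j\lesssim\int\Phi\,d\omega_{j+1}^++\frac1R,\qquad\int\Phi\,d\omega_j\ge\int\Phi\,d\omega_j^+-o(1).
\]
Since $J$ is fixed, \eqref{eq:nu} and induction give $\int F_\sigma(h_J)\,d\omega_J\gtrsim1$.

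Let $\Theta'$ be the set of $h\in\Omega$ which are not $\rho^2$-regular, or at which
\begin{equation}\label{eq:telescope}
F_{R^{-u}}(h)\lesssim F_{R^{-u-1}}(h)+1/R
\end{equation}
fails for some integer $u_0\le u<U'$. By Proposition \ref{prop:regular} and Corollary \ref{cor:compare}, it is a union of $O(1)$ sets which are thin at scales in $[u_0,U']$. By Lemma \ref{lem:thin}, the paths ending in $\Theta'$ contribute $O(1/Q)$ to $\int F_\sigma(h_J)\,d\omega_J$.

The measure $\omega_J$ has mass $O(1)$. Hence there is $h\in(\Orb(g)\cap\Omega)\setminus\Theta'$ with $F_\sigma(h)\gtrsim1$. Using \eqref{eq:telescope} a bounded number of times, we get $F_{\rho^{2A_1}}(h)\gtrsim1$, and so $F_{\rho^{2A_1}}(h)\ge\rho$ when $\rho$ is small. Lemma \ref{lem:spread}, applied to $h$ at scale $\rho^2$, shows that $g$ is $\rho^2$-spread. This proves Theorem \ref{thm:tech}. \qed

\begin{thebibliography}{BFLM11}

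\bibitem[AMZ21]{AMZ21}
H.~Ara\'ujo, C.~G. Moreira, and A.~Zamudio Espinosa.
Stable intersections of regular conformal Cantor sets with large Hausdorff dimensions.
Preprint, 2021.

\bibitem[ARW26]{ARW26}
A.~Algom, F.~Rodriguez Hertz, and Z.~Wang.
Absolutely continuous convolutions and projections of fractal measures.
arXiv:2609.36035, 2026.

\bibitem[BFLM11]{BFLM11}
J.~Bourgain, A.~Furman, E.~Lindenstrauss, and S.~Mozes.
Stationary measures and equidistribution for orbits of nonabelian semigroups on the torus.
\emph{J. Amer. Math. Soc.}, 24, 2011.

\bibitem[BH24]{BH24}
T.~B\'enard and W.~He.
Multislicing and effective equidistribution for random walks on some homogeneous spaces.
Preprint, 2024.

\bibitem[BH25]{BH25}
T.~B\'enard and W.~He.
Effective equidistribution of random walks on simple homogeneous spaces.
Preprint, 2025.

\bibitem[Bie20]{Bie20}
S.~Biebler.
A complex gap lemma.
\emph{Proc. Amer. Math. Soc.}, 148, 2020.

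\bibitem[Bou10]{Bou10}
J.~Bourgain.
The discretized sum-product and projection theorems.
\emph{J. Anal. Math.}, 112, 2010.

\bibitem[Buz97]{Buz97}
G.~T. Buzzard.
Infinitely many periodic attractors for holomorphic maps of 2 variables.
\emph{Ann. of Math. (2)}, 145, 1997.

\bibitem[He20]{He20}
W.~He.
Orthogonal projections of discretized sets.
\emph{J. Fractal Geom.}, 7, 2020.

\bibitem[HS12]{HS12}
M.~Hochman and P.~Shmerkin.
Local entropy averages and projections of fractal measures.
\emph{Ann. of Math. (2)}, 175, 2012.

\bibitem[JS26]{JS26}
X.~Jin and T.~Sahlsten.
Absolute continuity of projections and dimension conservation for self-similar sets and measures.
arXiv:2609.29301, 2026.

\bibitem[LM23]{LM23}
E.~Lindenstrauss and A.~Mohammadi.
Polynomial effective density in quotients of $\mathbb H^3$ and $\mathbb H^2\times\mathbb H^2$.
\emph{Invent. Math.}, 231, 2023.

\bibitem[Mat84]{Mat84}
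P.~Mattila.
Hausdorff dimension and capacities of intersections of sets in $n$-space.
\emph{Acta Math.}, 152, 1984.

\bibitem[MO15]{MO15}
A.~Mohammadi and H.~Oh.
Matrix coefficients, counting and primes for orbits of geometrically finite groups.
\emph{J. Eur. Math. Soc.}, 17, 2015.

\bibitem[MY01]{MY01}
C.~G. Moreira and J.-C. Yoccoz.
Stable intersections of regular Cantor sets with large Hausdorff dimensions.
\emph{Ann. of Math. (2)}, 154, 2001.

\bibitem[New79]{New79}
S.~E. Newhouse.
The abundance of wild hyperbolic sets and non-smooth stable sets for diffeomorphisms.
\emph{Publ. Math. Inst. Hautes \'Etudes Sci.}, 50, 1979.

\bibitem[Pal87]{Pal87}
J.~Palis.
Homoclinic orbits, hyperbolic dynamics and dimension of Cantor sets.
\emph{Contemp. Math.}, 58, 1987.

\bibitem[PS00]{PS00}
Y.~Peres and W.~Schlag.
Smoothness of projections, Bernoulli convolutions, and the dimension of exceptions.
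\emph{Duke Math. J.}, 102, 2000.

\bibitem[Sul79]{Sul79}
D.~Sullivan.
The density at infinity of a discrete group of hyperbolic motions.
\emph{Publ. Math. Inst. Hautes \'Etudes Sci.}, 50, 1979.

\bibitem[SW21]{SW21}
P.~Sarkar and D.~Winter.
Exponential mixing of frame flows for convex cocompact hyperbolic manifolds.
\emph{Compos. Math.}, 157, 2021.

\bibitem[Yav23]{Yav23}
A.~Yavicoli.
Thickness and a gap lemma in $\R^d$.
\emph{Int. Math. Res. Not.}, 2023.

\end{thebibliography}
\end{document}
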